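\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{assump}[thm]{Assumptions}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\diag}{diag}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Q}{\mathbb Q}
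\newcommand{\Z}{\mathbb Z}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\kb}{\overline{\kappa}}

\title{Geometric Galois representations with prescribed image and prescribed lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field, $p$ an odd prime, $\cG$ any compact open subgroup of a split simple $p$-adic group, and $\cH$ any open normal pro-$p$ subgroup of $\cG$. We determine when an odd surjection $\rb:\Gamma_F\to\cG/\cH$ has geometric lifts with image exactly $\cG$ which approximate given generic local lifts. We work under a hypothesis that holds, for example, if $\zeta_p\notin F(\rb)$. The only obstruction lies in the finite quotient of $\cH$ by its quasi-unipotent elements. We deduce a higher rank converse to Ribet's lemma, we realize Iwahori subgroups and all strongly connected symplectic extension graphs by geometric representations, and we decide which groups $\Gamma_0(p^n)$ over unramified rings are images of newforms. The main tool is a doubling method for non-abelian kernels.
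\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ramakrishna (\cite{Ram99}, \cite{Ram02}) discovered that Galois cohomology alone can lift an odd two-dimensional mod $p$ representation to a geometric one, once ramification is permitted at well-chosen auxiliary primes. The doubling method of \cite{KLR05} and \cite{HR08} and the relative deformation theory of Fakhruddin, Khare, and Patrikis (\cite{FKP21}, \cite{FKP22}) have carried this to reductive groups and to many reducible representations. One can also start from a representation modulo a higher power of the uniformizer (\cite{KR15}, \cite{NP26}; see also \cite{DT26}). These theorems lift through a principal congruence subgroup. In other words, they prescribe the reduction of one lattice.

A residually reducible representation has many stable lattices, and by Ribet's lemma \cite{Rib76} they carry different extension classes. Gee and Pozzi asked when two given non-split extensions, in opposite directions, come from two lattices of a single eigenform. Nikoloski \cite{Nik25} records this question and shows that the two extensions come from two newforms with a common weight, level, and character. The lattices of a representation and their reductions are governed by its image, so the question is the first case of the following one.

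\begin{quest}\label{question}
Which compact open subgroups $\cG$ of a $p$-adic group are images of geometric Galois representations? Which homomorphisms to a finite quotient of $\cG$ come from such a representation?
\end{quest}

Let $F$ be a totally real field and $p$ an odd prime. Let $E/\Q_p$ be finite, with ring of integers $\cO$, uniformizer $\varpi$, and residue field $k$. Let $G$ be a smooth affine $\cO$-group scheme such that $G^0$ is split semisimple, $G/G^0$ is finite \'etale, and $\fg=\mathrm{Lie}(G_E)$ is simple. Write $d_G$ for the number of positive roots. An involution $c\in G(E)$ is \emph{odd} if $\dim\fg^c=d_G$. We call a local representation $\Gamma_{F_v}\to G(E)$ \emph{generic} if
\begin{itemize}
\item $H^0(F_v,\fg(1))=0$, when $v\nmid p$;
\item it is de Rham and Hodge--Tate regular, and $D_{\mathrm{cris}}(\fg(1))^{\varphi=1}=0$, when $v\mid p$.
\end{itemize}
Both vanishing conditions hold if the Weil--Deligne representation on $\fg$ is pure.

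Fix a compact open subgroup $\cG\subset G(E)$, an open normal pro-$p$ subgroup $\cH\subset\cG$, and a continuous surjection $\rb:\Gamma_F\to\cG/\cH$. (A homomorphism which is not onto is handled by shrinking $\cG$.) Let $S$ be a finite set of finite places containing those above $p$ and those where $\rb$ ramifies. The chief factors of $\cG$ inside $\cH$ are simple $\mathbb F_p[\cG/\cH]$-modules, hence $\Gamma_F$-modules. Let $\Sigma$ be the set of their isomorphism classes, together with the trivial module $\mathbb F_p$. Put $K_0=F(\rb,\mu_p)$, and write $A^*$ for the Tate dual of $A$.

\begin{assump}\label{assumptions}\leavevmode
\begin{enumerate}
\item $A^*\notin\Sigma$ for every $A\in\Sigma$.
\item $H^1(\Gal(K_0/F),A^*)=0$ for every $A\in\Sigma$.
\item $\rb$ sends every complex conjugation to the image of an odd involution of $\cG$.
\item For each $v\in S$ we are given a generic lift $\rho_v:\Gamma_{F_v}\to\cG$ of $\rb|_{\Gamma_{F_v}}$.
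\end{enumerate}
\end{assump}

The first two conditions are close to those of \cite{FKP22} and \cite{Nik25}. They hold whenever $\zeta_p\notin F(\rb)$ (Lemma \ref{verify}).

An element is \emph{quasi-unipotent} if a positive power of it is unipotent. Let $\cH^u$ be the closed subgroup generated by the quasi-unipotent elements of $\cH$. It is normal in $\cG$, and it is open because nilpotent elements span $\fg$. By a \emph{regular geometric} representation we mean a finitely ramified one which is de Rham and Hodge--Tate regular above $p$.

\begin{theorem}[See \S\ref{limit}]\label{thmA}
Under Assumptions \ref{assumptions} the following are equivalent.
\begin{enumerate}
\item[(i)] For every open normal subgroup $\cU$ of $\cG$ there is a regular geometric lift $\rho$ of $\rb$ with image exactly $\cG$ such that, for each $v\in S$, $\rho|_{\Gamma_{F_v}}$ is congruent modulo $\cU$ to an $\cH$-conjugate of $\rho_v$.
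\item[(ii)] There is a surjective lift $\Gamma_F\to\cG/\cH^u$ of $\rb$ which is unramified outside $S$ and is $\cH$-conjugate to $\rho_v\bmod\cH^u$ at each $v\in S$.
\end{enumerate}
In particular, (i) holds if $\cH$ is generated by quasi-unipotent elements. In (i) one can require $\rho$ to have the Hodge type of $\rho_v$ at each $v\mid p$.
\end{theorem}

The field $E$ is never enlarged, and $p$ need not be large in terms of $G$. For a principal congruence subgroup $\cH$, Theorem \ref{thmA} is a variant of the results quoted above. What is new is that $\cH$ is arbitrary.

Here is the difficulty. The usual method filters $\cH$ and corrects the lift one abelian layer at a time, using primes whose inertia lies in that layer. Inertia at such a prime must be quasi-unipotent, and in general a layer contains no suitable element. For example, let $I_1\supset I_2\supset\cdots$ be the standard filtration of the pro-$p$ Iwahori subgroup of $\PGL_2(E)$. Unipotent elements generate $I_1$, but every unipotent element of $I_2$ lies in $I_3$. The layer $I_2/I_3$ must therefore be reached through commutators, and the problem is no longer linear.

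We solve it in \S\ref{doubling}. Suppose that we can only control a lift up to an error in some finite set. We lift many copies of the problem at once, one for each possible error, and we shift the target of each copy so as to cancel that error. All copies use the same auxiliary primes, and a commutator computation shows that they all acquire the same error. One copy is then an exact solution. The idea of lifting several representations with common auxiliary primes is taken from \cite{Nik25}. Controlling the differences between many solutions, rather than one solution, is the principle behind \cite{KLR05}, and in higher order it is central to Smith's method \cite{Smi17}. Embedding problems with nilpotent or solvable kernel and prescribed local behavior are solved in \cite{Neu79}, \cite{HW20}, and \cite{Dem26}, without our restriction on inertia at the auxiliary primes. In \S\ref{relative} we pass to the $p$-adic limit by adapting the relative deformation argument of \cite{FKP21}.

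\medskip

We turn to applications. Suppose that $G$ is connected and adjoint, and that its Weyl group contains $-1$. Let $T$ be a split maximal torus with root system $\Phi$, let $\alpha_1,\dots,\alpha_r$ be the simple roots, and let $\alpha_0$ be the lowest root. The Iwahori subgroup $I$ has the quotient
\[
I/I_2=T(k)\ltimes\bigoplus_{i=0}^r k(\alpha_i).
\]
A representation into $I$ thus has a semisimple part $\bar t:\Gamma_F\to T(k)$ and $r+1$ extension classes $c_i\in H^1(F,k(\chi_{\alpha_i}))$, where $\chi_\beta=\beta\circ\bar t$. For $\PGL_2$ these are the two classes of Ribet's lemma. For $\mathrm{PGSp}_{2r}$ they are the extension classes met along a complete periodic chain of lattices. The next theorem says that, in higher rank, all relations among these classes are local.

\begin{theorem}[See \S\ref{lattices}]\label{thmB}
Let $G$ be as above, of rank at least $3$ or of type $G_2$. Let $\bar t:\Gamma_F\to T(k)$ be odd, and assume that the mod $p$ cyclotomic character is not of the form $\chi_\beta^{p^j}\chi_\gamma$ with $\beta,\gamma\in\Phi\cup\{0\}$ and $j\geq0$. Let $c_i\in H^1(F,k(\chi_{\alpha_i}))$, $0\le i\le r$, be arbitrary. If $(\bar t,c_0,\dots,c_r)$ has a generic lift to $I$ at the places above $p$ and at the places where it ramifies, then it comes from a regular geometric representation $\Gamma_F\to I$ whose image contains $I_2$.
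\end{theorem}

If only the image is prescribed, no local hypothesis is needed.

\begin{theorem}[See \S\ref{lattices}]\label{thmC}
Let $F$, $p$, and $E$ be arbitrary as above.
\begin{enumerate}
\item Let $\cH\subset G(E)$ be an open pro-$p$ subgroup generated by quasi-unipotent elements. Let $\Delta\subset G(E)$ be a finite abelian subgroup which normalizes $\cH$ and contains an odd involution. Then $\Delta\cH$ is the image of a regular geometric representation of $\Gamma_F$.
\item This holds in particular for the Iwahori subgroup of every split adjoint group of type $A_1$, $B_n$, $C_n$, $D_{2n}$, $E_7$, $E_8$, $F_4$, or $G_2$.
\item Every strongly connected directed graph on $\{\pm1,\dots,\pm n\}$ without loops which is invariant under $(i,j)\mapsto(-j,-i)$ is the extension graph of a regular geometric representation $\Gamma_F\to\GSp_{2n}(\cO)$.
\end{enumerate}
\end{theorem}

The extension graph has the residual constituents as vertices, and an edge for each non-split extension found in the reduction of a stable lattice. Bella\"iche's generalization of Ribet's lemma \cite{Bel03} says that it is strongly connected for an irreducible representation, so (3) is a converse. Examples for abstract groups are given in \cite{BeG06} and \cite{Sud26}. Images containing a pro-$p$ Iwahori subgroup over $\Z_p$ were obtained from $p$-rational fields by Greenberg \cite{Gre16} and Cornut--Ray \cite{CR18}. Those constructions impose no de Rham condition.

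Finally we return to modular forms, where the obstruction in Theorem \ref{thmA} is already visible.

\begin{theorem}[See \S\ref{modular}]\label{thmD}
Let $p\ge5$, $F=\Q$, and $G=\PGL_2$.
\begin{enumerate}
\item The representations given by Theorems \ref{thmA} and \ref{thmC}(1) are projectivizations of representations attached to newforms of weight at least $2$.
\item Let $E/\Q_p$ be unramified and $n\geq1$. The group $\Gamma_0(p^n)\subset\PGL_2(\cO)$ of elements which are upper triangular modulo $p^n$ is the projective image of a newform if and only if $E=\Q_p$ or $n\le2$.
\end{enumerate}
\end{theorem}

We do not answer Question \ref{question} in all cases. Assumptions \ref{assumptions} exclude $p=2$ and the case where $\mu_p$ is a chief factor. We prove automorphy only for $\PGL_2$ over $\Q$.

\section{Notation}

All homomorphisms and cocycles are continuous, and generation of profinite groups is topological. We write $\Gamma_v=\Gamma_{F_v}$, $\kappa$ for the $p$-adic cyclotomic character, and $\kb$ for its reduction. ``Place'' means finite place unless we say otherwise. Since $p$ is odd, the infinite places contribute nothing to $H^1$ or $H^2$ of a $p$-primary module.

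For $w\nmid p$ let $q_w$ be the size of the residue field. The quotient of $\Gamma_w$ by the prime-to-$p$ part of inertia is generated by a Frobenius lift $\sigma_w$ and a generator $\tau_w$ of inertia, subject to $\sigma_w\tau_w\sigma_w^{-1}=\tau_w^{q_w}$. When we choose $w$ by the Chebotarev density theorem we also choose an embedding $\Gamma_w\to\Gamma_F$.

We identify $\mu_{p^\infty}$ with $\Q_p/\Z_p$ as a group. Let $A$ be a finite $p$-primary module, unramified at $w\nmid p$. For a suitable $\tau_w$, the local Tate pairing of $z\in H^1(F_w,A)$ with an unramified $\psi\in H^1(F_w,A^*)$ is
\begin{equation}\label{tame}
\langle z,\psi\rangle_w=\langle z(\tau_w),\psi(\sigma_w)\rangle .
\end{equation}

Let $\mathcal L_v\subset H^1(F_v,A)$ be subgroups, almost all equal to the unramified subgroup. Let $\Sel\subset H^1(F,A)$ and $\Sel^*\subset H^1(F,A^*)$ be the Selmer groups defined by the $\mathcal L_v$ and by their annihilators. We use the Poitou--Tate exact sequence
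\begin{equation}\label{PT}
H^1(F,A)\longrightarrow\bigoplus_vH^1(F_v,A)/\mathcal L_v\longrightarrow(\Sel^*)^\vee
\end{equation}
and the Greenberg--Wiles formula, in which $v$ also runs over the infinite places:
\begin{equation}\label{GW}
\frac{|\Sel|}{|\Sel^*|}=\frac{|H^0(F,A)|}{|H^0(F,A^*)|}\prod_v\frac{|\mathcal L_v|}{|H^0(F_v,A)|}.
\end{equation}
See \cite[Chapter VIII]{NSW08}. The lower central series of a group is $N=\gamma_1N\supset\gamma_2N\supset\cdots$, and $N'=\gamma_2N$. The adjoint action is written by juxtaposition.

\section{Doubling method}\label{doubling}

\subsection{Set-up}

In this section $K_0/F$ is any finite Galois extension containing $\mu_p$, and $\Sigma$ is any set of simple $\mathbb F_p[\Gal(K_0/F)]$-modules which contains $\mathbb F_p$ and satisfies (1) and (2) of Assumptions \ref{assumptions}.

Call a finite Galois extension $K/F$ \emph{admissible} if $\Gal(KK_0/K_0)$ is a $p$-group whose $\Gamma_F$-chief factors lie in $\Sigma$. Composita and Galois subextensions of admissible extensions are admissible. So are the fields $F(\mu_{p^n})$.

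\begin{lem}\label{vanishing}
Let $A$ be a finite $\Gamma_F$-module with composition factors in $\Sigma$, and let $K$ be an admissible extension which splits $A^*$.
\begin{enumerate}
\item $H^0(F,A^*)=0$, and every non-zero class in $H^1(F,A^*)$ is non-zero on $\Gamma_K$.
\item For all large enough finite sets $S$, no non-zero class in $H^1(F,A^*)$ is trivial at $S$ and unramified elsewhere.
\item The map $H^2(F,A)\to\prod_vH^2(F_v,A)$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) we may assume $K\supset K_0$, and we must show that $H^0$ and $H^1$ of $\Gal(K/F)$ with coefficients in $A^*$ vanish. By d\'evissage we may assume $A\in\Sigma$. Then $A^*$ is simple and not in $\Sigma$. So it is non-trivial, and there is no non-zero equivariant homomorphism $\Gal(K/K_0)\to A^*$. Inflation-restriction and Assumptions \ref{assumptions}(2) finish the proof.

By (1) and Chebotarev, every non-zero class in $H^1(F,A^*)$ is non-zero at some place. This gives (3) by duality. It also gives (2), since only finitely many classes are unramified outside a given finite set.
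\end{proof}

\begin{defn}
A \emph{lifting problem} consists of a finite group $\Pi$, a normal $p$-subgroup $N$, and a surjection $\overline\phi:\Gamma_F\to\Pi/N$ such that:
\begin{itemize}
\item $F(\overline\phi)$ is admissible and contains $\mu_{p^n}$, where $p^n$ is a fixed multiple of the exponent of $N$;
\item the chief factors of $\Pi$ inside $N$ lie in $\Sigma$.
\end{itemize}
We then view $\kappa\bmod p^n$ as a character of $\Pi$. A \emph{type} is a pair $(s,t)\in\Pi\times N$ with $sts^{-1}=t^{\kappa(s)}$. A \emph{generating list} is a finite family of types whose second entries generate $N$ as a normal subgroup of $\Pi$.

Let $w\nmid p$ be unramified for $\overline\phi$. A lift $\phi$ of $\overline\phi$ \emph{has type $(s,t)$ at $w$} if $(\phi(\sigma_w),\phi(\tau_w))$ is $\Pi$-conjugate to $(s,t)$ for some choice of $\sigma_w$ and $\tau_w$.
\end{defn}

Note that the field cut out by any lift $\Gamma_F\to\Pi$ of $\overline\phi$ is again admissible.

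\begin{thm}\label{finite}
Let $m\ge1$ and $l=\lceil m/2\rceil$. Consider a lifting problem with $\gamma_{l+1}N=1$. Let $S$ be a finite set of places containing those above $p$ and those where $\overline\phi$ ramifies, and let $\phi_v:\Gamma_v\to\Pi$ be a lift of $\overline\phi|_{\Gamma_v}$ for each $v\in S$. Let $((s_j,t_j))_{j\in J}$ be the disjoint union of $m$ generating lists. Then there are a surjective lift $\phi:\Gamma_F\to\Pi$ of $\overline\phi$ and distinct places $w_j\notin S$ such that:
\begin{enumerate}
\item $\phi|_{\Gamma_v}$ is $N$-conjugate to $\phi_v$ for $v\in S$;
\item $\phi$ is unramified outside $S\cup\{w_j\}_{j\in J}$;
\item $\phi$ has type $(e_js_j,t_j)$ at $w_j$ for some $e_j\in\gamma_lN$, and $e_j=1$ if $m$ is even.
\end{enumerate}
\end{thm}

We prove this by induction on $m$, for all lifting problems at once. We may always enlarge $S$, taking unramified lifts at the added places. In particular surjectivity needs no further attention: add places split in $F(\overline\phi)$, and send their Frobenius elements to generators of $N/N'$.

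\subsection{Lifting through an abelian kernel}

The first step is a standard duality argument (cf.\ \cite[\S3]{FKP22}).

\begin{proof}[Proof of Theorem \ref{finite} for $m=1$]
Here $N$ is abelian. Local lifts exist at all places, so by Lemma \ref{vanishing}(3) there is a global lift $\phi_0$. Enlarge $S$ so that $\phi_0$ is unramified outside $S$. For $v\in S$ write $\phi_v=z_v\phi_0$ with $z_v\in Z^1(\Gamma_v,N)$.

Put $K=F(\overline\phi)$, and let $V\subset H^1(F,N^*)$ be the finite group of classes unramified outside $S$. The homomorphism
\[
\Gamma_K^J\longrightarrow V^\vee,\qquad(x_j)\longmapsto\Big(\psi\mapsto\sum_j\langle t_j,\psi(x_j)\rangle\Big)
\]
is onto. Indeed, suppose that its image annihilates $\psi$. Then the $\Gamma_F$-submodule $\psi(\Gamma_K)$ of $N^*$ annihilates every $t_j$, hence all their conjugates, hence $N$. So $\psi=0$ by Lemma \ref{vanishing}(1).

Choose $y_j\in\Gamma_F$ with $\overline\phi(y_j)=s_jN$. The relation $s_jt_js_j^{-1}=t_j^{\kappa(s_j)}$ shows that $\langle t_j,\psi(y_j)\rangle$ depends only on the class of $\psi$. For $x\in\Gamma_K$ we have $\psi(xy_j)=\psi(x)+\psi(y_j)$. We can therefore choose $x_j\in\Gamma_K$ such that
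\[
\sum_{v\in S}\langle z_v,\psi\rangle_v+\sum_j\langle t_j,\psi(x_jy_j)\rangle=0\qquad\text{for all }\psi\in V.
\]
Choose distinct places $w_j\notin S$ such that $\sigma_{w_j}$ agrees with $x_jy_j$ on the extension of $K$ cut out by $V$. Then $q_{w_j}\equiv\kappa(s_j)\pmod{p^n}$, so $(\sigma_{w_j},\tau_{w_j})\mapsto(s_j,t_j)$ defines a local lift. Write it as $z_{w_j}\phi_0$, so that $z_{w_j}(\tau_{w_j})=t_j$.

Apply \eqref{PT} with $\mathcal L_v=0$ for $v\in S$ and $\mathcal L_v$ unramified elsewhere. The dual Selmer group is $V$, and by \eqref{tame} the family $(z_v)_{v\in S\cup\{w_j\}}$ annihilates it. So there is a global cocycle $h$ which is cohomologous to $z_v$ for $v\in S$, differs from $z_{w_j}$ by an unramified cocycle, and is unramified elsewhere. Take $\phi=h\phi_0$.
\end{proof}

\subsection{Lifting through a nilpotent kernel}

\begin{proof}[Proof of Theorem \ref{finite} for $m\ge2$]
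The group $A=\gamma_lN$ is central in $N$, and so it is a $\Gamma_F$-module. If $m$ is odd then $l\ge2$ and $A\subset N'$. Enlarge $S$ so that Lemma \ref{vanishing}(2) holds for $A$. Write $J=J_0\sqcup J_1$, where $J_0$ indexes one of the generating lists. Define the finite set of possible errors
\[
\Omega=A^{J_1}\quad\text{if $m$ is even},\qquad\Omega=\prod_{v\in S}Z^1(\Gamma_v,A)\quad\text{if $m$ is odd}.
\]

\emph{Step 1: a lifting problem with one coordinate for each error.}
For each $g\in\Omega$ apply the case $m=1$ to $(\Pi/N',N/N')$, the lifts $\phi_v$, and the list $J_0$. We get a lift $\phi_g:\Gamma_F\to\Pi/N'$ and a set $B_g$ of auxiliary places indexed by $J_0$.

We arrange two further properties by imposing unramified lifts at extra places. First, fix a large finite set $S_1$ of places outside $S$ which split in $F(\overline\phi)$. Prescribe the $\phi_g$ there so that the tuples $(\phi_g(\sigma_v))_g$, $v\in S_1$, generate $(N/N')^\Omega$. Second, construct the $\phi_g$ one after another, so that the sets $B_g$ are pairwise disjoint.

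Let $\widetilde\Pi\subset\Pi^\Omega$ be the group of tuples whose entries are all congruent modulo $N$. Let $\widetilde N\subset N^\Omega$ be the group of tuples whose entries are all congruent modulo $N'$. We embed $\Pi$ in $\widetilde\Pi$ diagonally. By the choice of $S_1$ the tuple $(\phi_g)_g$ induces a surjection $\Gamma_F\to\widetilde\Pi/\widetilde N$. It is unramified outside $\widetilde S=S\cup S_1\cup\bigcup_gB_g$. This is again a lifting problem, because all new chief factors are subquotients of $N^\Omega$. By Lemma \ref{power}, the second entries of any generating list normally generate $\widetilde N$, and
\begin{equation}\label{common}
\gamma_l\widetilde N=A\quad\text{(embedded diagonally)},\qquad\gamma_{l+1}\widetilde N=1.
\end{equation}

\emph{Step 2: local lifts to $\widetilde\Pi$.}
We choose them as follows.
\begin{itemize}
\item At $v\in S$, the coordinate $g$ is an $N$-conjugate of $\phi_v$ if $m$ is even, and of $g_v\phi_v$ if $m$ is odd. We take the conjugate so that it lifts $\phi_g|_{\Gamma_v}$. In the odd case this is possible because $A\subset N'$.
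\item At $v\in S_1$ we take an unramified lift.
\item Let $w\in B_g$ have index $j\in J_0$. Modulo $N'$ we have $\phi_g(\sigma_w)=es$ and $\phi_g(\tau_w)=t$, where $(s,t)$ is conjugate to $(s_j,t_j)$ and $e\in N$. Choose lifts $a_{g'}\in\Pi$ of $\phi_{g'}(\sigma_w)$ for all $g'$, with $a_g=es$. Send $\sigma_w$ to $(e^{-1}a_{g'})_{g'}$. Send $\tau_w$ to the tuple with $t$ in coordinate $g$ and $1$ elsewhere. This is a lift because the diagonal element $e$ lies in $\widetilde N$. Its coordinate $g$ has type $(s_j,t_j)$, and its other coordinates are unramified.
\end{itemize}

\emph{Step 3: $m$ even.}
For $j\in J_1$ put $\widetilde s_j=(g_js_j)_{g\in\Omega}$. Since $A$ is central in $N$, the pairs $(\widetilde s_j,t_j)$ are types, and they form $m-1$ generating lists. Apply the case $m-1=2l-1$ to $(\widetilde\Pi,\widetilde N)$. We get a lift $\widetilde\phi$ of type $(e_j\widetilde s_j,t_j)$ at new places $w_j$, $j\in J_1$. By \eqref{common} each $e_j$ is a diagonal element of $A$. Put $g=(e_j^{-1})_j\in\Omega$, and let $\phi$ be the coordinate $g$ of $\widetilde\phi$. It has exactly the required types at $B_g$ and at the $w_j$. It is $N$-conjugate to $\phi_v$ at $v\in S$, and it is unramified at all other places.

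\emph{Step 4: $m$ odd.}
By \eqref{common} the group $\widetilde N/A$ has class at most $l-1$. Apply the case $m-1=2(l-1)$ to $(\widetilde\Pi/A,\widetilde N/A)$, with the diagonal types $(s_j,t_j)$, $j\in J_1$. We get a homomorphism $\Gamma_F\to\widetilde\Pi/A$ and new places $w_j$. At every place it has a lift $\widetilde\phi_v$ to $\widetilde\Pi$. We take an $\widetilde N$-conjugate of the lift of Step 2 on $\widetilde S$, a lift of type $(s_j,t_j)$ at $w_j$, and an unramified lift elsewhere.

By Lemma \ref{vanishing}(3) there is a global lift $\widetilde\phi:\Gamma_F\to\widetilde\Pi$. Write $\widetilde\phi|_{\Gamma_v}=\epsilon_v\widetilde\phi_v$ with $\epsilon_v\in Z^1(\Gamma_v,A)$. Apply \eqref{PT} with no condition on $S$ and the unramified condition elsewhere. The dual Selmer group vanishes by the choice of $S$. So after multiplying $\widetilde\phi$ by a global cocycle we may assume that $\epsilon_v$ is unramified for all $v\notin S$.

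Put $g=(\epsilon_v^{-1})_{v\in S}\in\Omega$, and let $\phi$ be the coordinate $g$ of $\widetilde\phi$. At $v\in S$ the central factors $\epsilon_v$ and $g_v$ cancel, which gives (1). At $B_g$ and at the $w_j$ the types are as required, except that Frobenius is multiplied by an element of $A$. This gives (3). At all other places $\phi$ is unramified.
\end{proof}

\section{Relative deformation theory}\label{relative}

We keep Assumptions \ref{assumptions}. Until the proof of Theorem \ref{thmA} at the end of the section we assume that $\cH=\cH^u$.

Fix a split maximal torus $T\subset G^0$, a root $\alpha$, and a non-zero $X\in\fg_\alpha$. Since $\fg$ is simple and $\cG$ is compact open, $L=\cO[\cG]X$ is a lattice in $\fg$. Clearly $X\notin\varpi L$. We take $X$ so small that $[L,L]\subset pL$ and that $\exp$ identifies $L$, with its Campbell--Hausdorff law, with an open subgroup of $\cH$. The groups $\cU_n=\exp(\varpi^nL)$ are normal in $\cG$. For $b\ge M$ the group $\cU_M$ acts trivially on $L/\varpi^ML$, and $z\mapsto\exp(\varpi^bz)$ is an equivariant isomorphism $L/\varpi^ML\to\cU_b/\cU_{b+M}$.

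Let $f:L\to\cO$ be a surjective linear form which is a multiple of $d\alpha$ on $\mathrm{Lie}(T)$ and vanishes on all root spaces. Its $\cG$-translates span a lattice containing $\varpi^{b_1}\mathrm{Hom}(L,\cO)$ for some $b_1$. Let $b_2$ be the constant of Lemma \ref{lazard}. We fix
\[
M=b_1+b_2+2,\qquad W=L/\varpi^ML,\qquad W_1=\varpi^{M-1}W.
\]

\subsection{Local conditions}

The following notion is modelled on \cite[Proposition 4.7]{FKP21}.

\begin{defn}
A \emph{local condition of level $c\ge M$} at $v$ is a pair $(D_v,Z_v)$. Here $D_v$ is a compact set of homomorphisms $\Gamma_v\to\cG$, all congruent modulo $\cU_M$, and $Z_v\subset Z^1(\Gamma_v,W)$ is a free $\cO/\varpi^M$-submodule containing the coboundaries. We require that for all $r\in D_v$, $z\in Z_v$, and $b\ge c$ some element of $D_v$ is congruent to $\exp(\varpi^bz)r$ modulo $\cU_{b+M}$. The \emph{rank} of the condition is the rank of $Z_v$.
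\end{defn}

A $\cG$-conjugate of a local condition is a local condition of the same level and rank.

We now fix the behavior at all auxiliary places. Choose quasi-unipotent generators $t_1,\dots,t_r$ of $\cH$. In the Jordan decomposition $t_j=\zeta_j\exp(Y_j)$ the element $\zeta_j$ has $p$-power order. The Jacobson--Morozov theorem in the centralizer of $\zeta_j$ gives a cocharacter $\lambda_j$ of this centralizer such that $Y_j$ has weight $2$ and $\ker(\mathrm{ad}\,Y_j)\subset\fg$ has only non-negative weights. If $Y_j=0$ we take $\lambda_j=1$. Choose an integer $a$ and put
\[
q=(1+p^a)^2,\qquad s_j=\lambda_j(1+p^a).
\]
We take $a$ so large that the $s_j$ and $\alpha^\vee(1+p^a)$ lie in $\cH$, that $\zeta_j^q=\zeta_j$, and that $q\in\kappa(\Gamma_{K_0})$. Then $s_jt_js_j^{-1}=t_j^q$. Finally put $t_0=1$, and choose a regular element $s_0\in T(E)\cap\cH$ with $\alpha(s_0)=q$. It is obtained by multiplying $\alpha^\vee(1+p^a)$ by a general element of $\ker\alpha$ close to $1$.

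\begin{prop}\label{local}
There is an integer $c\geq M$ with the following properties.
\begin{enumerate}
\item For $v\in S$ the lift $\rho_v$ belongs to a local condition of level $c$. Its rank is $\dim\fg$ if $v\nmid p$, and $\dim\fg+[F_v:\Q_p]d_G$ if $v\mid p$. In the second case all its members are de Rham with the Hodge type of $\rho_v$.
\item Let $n$ be given and let $n'$ be large enough in terms of $n$. Let $0\le j\le r$, and let $w$ be a place with $q_w\equiv q\pmod{p^{n'}}$. Then there is a local condition at $w$ of level $c$ and rank $\dim\fg$, one of whose members sends $(\sigma_w,\tau_w)$ to $(s_j,t_j)$ modulo $\cU_n$. If $j=0$, then $Z_w$ consists of the cocycles $z$ with $f(z(\sigma_w))=0$ and $z(\tau_w)\in\cO X$.
\end{enumerate}
\end{prop}

The point is that $c$ depends neither on $n$ nor on $w$.

\begin{proof}
In each of the finitely many cases we construct an analytic family $y(u,x)$ as in Lemma \ref{analytic}. That lemma gives the local conditions and the constant $c$. In (2) we use the value $u=q_w-q$, and $y(u,0)\equiv y(0,0)\pmod{\cU_n}$ once $n'$ is large.

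(1) Choose a faithful representation of $G_E$ and a $\cG$-stable lattice in it. Consider the rigid generic fiber of the lifting ring of the reduction of $\rho_v$ on this lattice. If $v\mid p$, use instead Kisin's potentially semistable quotient \cite{Kis08} for the Hodge type and inertial type of $\rho_v$. Let $\mathcal X$ be the closed subspace on which the representation factors through $G$. Evaluation at a finite set of generators of $\Gamma_v$ embeds $\mathcal X$ in a power of $G$.

The completed local ring of $\mathcal X$ at $\rho_v$ classifies the lifts of $\rho_v$ to Artin local $E$-algebras, potentially semistable ones if $v\mid p$. It does not depend on the lattice, and its formation commutes with finite extension of $E$. After such an extension $\rho_v$ is conjugate into $G(\cO)$. Bellovin and Gee \cite[\S3.3]{BG19} prove that the generic fibers of the corresponding $G$-valued lifting rings are equidimensional, of dimension equal to the rank stated in (1). So this is the dimension of $\mathcal X$ at $\rho_v$.

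The tangent space is $Z^1(\Gamma_v,\fg)$ if $v\nmid p$, and is contained in the preimage there of $H^1_g$ if $v\mid p$. By local duality and \cite[\S3]{BK90}, the dimension of these spaces exceeds the stated rank by $\dim H^0(F_v,\fg(1))$ and $\dim D_{\mathrm{cris}}(\fg(1))^{\varphi=1}$ respectively. Since $\rho_v$ is generic, $\mathcal X$ is smooth at $\rho_v$. We let $y$ be a chart of the manifold $\mathcal X(E)$ at $\rho_v$, independent of $u$. This manifold contains all nearby conjugates of $\rho_v$, and the Hodge type is locally constant on it.

(2) Suppose first that $j\ge1$. Near $(0,s_j,t_j)$ consider the analytic equation
\[
sts^{-1}=t^q\exp(u\log t)
\]
in $(u,s,t)\in E\times G(E)^2$. For small $u\in\Z_p$ the right side is $t^{q+u}$. The derivative of the equation in $(s,t)$ is
\[
\fg^2\longrightarrow\fg,\qquad(x,x')\longmapsto(1-t_j^q)x+\big(s_j-(1+t_j+\dots+t_j^{q-1})\big)x'.
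\]
Let $Y$ be orthogonal to its image under the Killing form. Then $Y$ is fixed by $t_j^q$, hence by $t_j$, and therefore $s_jY=q^{-1}Y$. So $Y$ commutes with $Y_j$ and has weight $-2$ for $\lambda_j$, which forces $Y=0$. The derivative is thus onto. The implicit function theorem gives $y$, with $\cT$ the kernel of the derivative. This kernel has dimension $\dim\fg$, and it contains the tangent space to the conjugacy class because the equation is invariant under conjugation.

For $j=0$ take $\xi\in\bigoplus_\beta\fg_\beta$, $\eta\in\ker d\alpha$, and $x\in\fg_\alpha$, all small, and consider the conjugate by $\exp\xi$ of the pair
\[
\Big(\exp(\eta)\,\alpha^\vee\big((1+u/q)^{1/2}\big)s_0,\ \exp x\Big).
\]
It satisfies the tame relation with exponent $q+u$. The derivative at the origin in $(\xi,\eta,x)$ is $((1-s_0)\xi+\eta,x)$. Since $s_0$ is regular, this is an isomorphism onto $\cT=\ker(f\otimes E)\oplus\fg_\alpha$, which has dimension $\dim\fg$.
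\end{proof}

\subsection{Relative Selmer groups}

Let $\cU$ be an open normal subgroup of $\cG$. Fix $n\ge c+M$ such that $\cU_{n+1-M}$ lies in $\cU$ and in the Frattini subgroup of $\cH$. Fix $n'$ as in Proposition \ref{local}(2), and so large that $p^{n'}$ is a multiple of the exponent of $\cH/\cU_n$. Put
\[
\Pi=\cG/\cU_n\times_{\cG/\cH}\Gal\big(K_0(\mu_{p^{n'}})/F\big),\qquad N=\cH/\cU_n.
\]
This defines a lifting problem. Let $\delta\in\Gal(K_0(\mu_{p^{n'}})/K_0)$ satisfy $\kappa(\delta)=q$. The types $((s_j,\delta),(t_j,1))$ for $1\le j\le r$ form a generating list.

Apply Theorem \ref{finite} with the lifts induced by the $\rho_v$ and with a large even number of copies of this list. We obtain a surjection $\phi:\Gamma_F\to\Pi$. Put $K=F(\phi)$, and let $\rho_n:\Gamma_F\to\cG/\cU_n$ be the first component of $\phi$.

Let $S'$ be the union of $S$ and the auxiliary places. By Proposition \ref{local}, after conjugation, we have at every $v\in S'$ a local condition $(D_v,Z_v)$ of level $c$ which contains a lift of $\rho_n|_{\Gamma_v}$. Below we enlarge $S'$ by places that carry the condition with $j=0$, and what we say now remains valid. For $v\notin S'$ let $Z_v$ be the module of unramified cocycles.

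Let $\cZ\subset Z^1(\Gamma_F,W)$ be the finite $\cO$-module of cocycles whose restrictions lie in $Z_v$ for all $v$. Let $\Sel^*\subset H^1(F,W^*)$ be the dual Selmer group. For $\psi\in\Sel^*$ write $\overline\psi$ for its image in $H^1(F,W_1^*)$. Following \cite{FKP21}, we call the group of all $\overline\psi$ the \emph{relative dual Selmer group}.

\begin{lem}\label{balance}
If the relative dual Selmer group is non-zero, then there is $\xi\in\cZ$ with $f(\xi(\Gamma_K))\ne0$.
\end{lem}

\begin{proof}
The image of $Z_v$ in $H^1(F_v,W)$ has order $|Z_v|\,|H^0(F_v,W)|/|W|$. By the ranks in Proposition \ref{local}, the finite places contribute $|\cO/\varpi^M|^{[F:\Q]d_G}$ to the product in \eqref{GW}. All involutions of $\cG/\cU_n$ above a given involution of $\cG/\cH$ are conjugate, so by oddness the infinite places contribute the inverse of this number. Also $H^0(F,W^*)=0$ by Lemma \ref{vanishing}. Counting cocycles instead of classes, we get
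\[
|\cZ|=|W|\cdot|\Sel^*|.
\]
The same formula holds for $W'=\varpi W$ with the conditions $\varpi Z_v$. Denote the corresponding groups by $\cZ'$ and $\Sel'^*$. Since the $Z_v$ are free, $\cZ'=\cZ[\varpi^{M-1}]$.

Dualizing $\varpi:W\to W'$ gives an exact sequence $0\to W'^*\to W^*\to W_1^*\to0$. As $H^0(F,W_1^*)=0$, it embeds $\Sel'^*$ in the kernel of $\psi\mapsto\overline\psi$. By hypothesis, then, $|\Sel'^*|<|\Sel^*|$, and so
\[
|\varpi^{M-1}\cZ|=|\cZ|/|\cZ'|>|L/\varpi L|.
\]
The module of coboundaries is a quotient of $L$, so its $\varpi$-torsion has order at most $|L/\varpi L|$. Hence there is $\xi\in\cZ$ such that $\varpi^{M-1}\xi$ is not a coboundary.

Suppose that $f(\xi(\Gamma_K))=0$. The group $\xi(\Gamma_K)$ is $\cG$-stable, so it is killed by all translates of $f$, and hence by $\varpi^{b_1}$. Thus $\varpi^{b_1}\xi$ comes from $H^1(\Pi,W)$. By Lemma \ref{lazard}, $\varpi^{b_1+b_2}\xi$ is a coboundary. This is a contradiction.
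\end{proof}

\subsection{Annihilating the relative dual Selmer group}\label{limit}

\begin{prop}\label{kill}
After adding finitely many places to $S'$, each with the local condition for $j=0$, the relative dual Selmer group is zero.
\end{prop}

\begin{proof}
Suppose that $\psi\in\Sel^*$ has $\overline\psi\ne0$. It suffices to find one new place which makes the finite group $\cZ$ strictly smaller.

By Lemma \ref{vanishing}(1), $\overline\psi(\Gamma_K)$ is a non-zero $\Gamma_F$-stable subgroup of $W_1^*$. The vector $X_1=\varpi^{M-1}X$ generates $W_1$ over $\cO[\cG]$. So, after multiplying $\psi$ by a unit of $\cO$, the homomorphism $x\mapsto\langle X_1,\psi(x)\rangle$ is non-zero on $\Gamma_K$. Let $\xi$ be as in Lemma \ref{balance}, and choose $y\in\Gamma_F$ with $\phi(y)=(s_0,\delta)$. Each of the equations
\[
\langle X_1,\psi(xy)\rangle=0,\qquad f(\xi(xy))=0
\]
holds on at most one coset of a subgroup of $\Gamma_K$ of index at least $p\ge3$. Hence both fail for some $x\in\Gamma_K$.

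Choose $w\notin S'$ such that $\sigma_w$ agrees with $xy$ on the extension of $K$ cut out by $\psi$ and $\xi$. Then $q_w\equiv q\pmod{p^{n'}}$, and $\rho_n$ sends $(\sigma_w,\tau_w)$ to $(s_0,1)$. Add $w$ to $S'$ with the condition for $j=0$.

Let $h$ lie in the new group $\cZ$, so that $h(\tau_w)\in\cO X$. If $h(\tau_w)\neq0$, then some multiple of $h$ takes the value $X_1$ at $\tau_w$. By \eqref{tame} this multiple pairs non-trivially with $\psi$ at $w$. It pairs trivially with $\psi$ at every other place, which contradicts global reciprocity. So $h$ is unramified at $w$ and lies in the old group $\cZ$. The inclusion is strict because $f(\xi(\sigma_w))\ne0$.
\end{proof}

\begin{thm}\label{padic}
Assume $\cH=\cH^u$. Then statement (i) of Theorem \ref{thmA} holds, with the given Hodge types.
\end{thm}

\begin{proof}
Take $S'$ as in Proposition \ref{kill}. For $i\ge n$ we construct homomorphisms $\rho_i:\Gamma_F\to\cG/\cU_i$ with three properties. They are unramified outside $S'$. For $v\in S'$ the restriction $\rho_i|_{\Gamma_v}$ is the reduction of some $r_v\in D_v$. Finally $\rho_{i+1}\equiv\rho_i\pmod{\cU_{i+1-M}}$. This congruence implies that the Galois module $W$, and hence $\Sel^*$, is the same for all $i$.

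Suppose $\rho_i$ is given. Put $b=i+1-M\ge c$. Identify $\cU_b/\cU_{i+1}$ with $W$, so that $\cU_i/\cU_{i+1}$ is $W_1$. By Lemma \ref{vanishing}(3) there is a lift $\rho':\Gamma_F\to\cG/\cU_{i+1}$ of $\rho_i$. For $v\notin S'$ let $r_v$ be an unramified lift of $\rho_i|_{\Gamma_v}$, equal to $\rho'|_{\Gamma_v}$ when this is unramified. Then for every $v$ we have $r_v\equiv\exp(\varpi^be_v)\rho'\pmod{\cU_{i+1}}$ with $e_v\in Z^1(\Gamma_v,W_1)$. For $\psi\in\Sel^*$,
\[
\sum_v\langle e_v,\psi\rangle_v=\sum_v\langle e_v,\overline\psi\rangle_v=0.
\]
By \eqref{PT}, and because $Z_v$ contains the coboundaries, there is $h\in Z^1(\Gamma_F,W)$ with $h|_{\Gamma_v}=e_v+z_v$ and $z_v\in Z_v$ for all $v$. Put $\rho_{i+1}=\exp(\varpi^bh)\rho'$. Its restriction to $\Gamma_v$ is $\exp(\varpi^bz_v)r_v$. This is unramified for $v\notin S'$, and it is the reduction of an element of $D_v$ for $v\in S'$.

The $\rho_i$ converge to a homomorphism $\rho:\Gamma_F\to\cG$, unramified outside $S'$. Since $D_v$ is compact it contains $\rho|_{\Gamma_v}$. So $\rho$ is regular geometric with the given Hodge types. The congruence $\rho\equiv\rho_n\pmod{\cU_{n+1-M}}$ gives the required behavior at $S$. It also shows that $\rho$ is onto modulo the Frattini subgroup of $\cH$, and hence onto.
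\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Now let $\cH$ be arbitrary. Assume (i), and take $\cU=\cH^u$. For $v\notin S$ the image of inertia under $\rho$ lies in $\cH$. By Grothendieck's monodromy theorem it consists of quasi-unipotent elements. So $\rho\bmod\cH^u$ is unramified outside $S$, and (ii) follows.

Conversely, let $\rb'$ be a lift as in (ii). The field $F(\rb',\mu_p)$ is admissible, so by Lemma \ref{vanishing}(1) the homomorphism $\rb'$ satisfies (1) and (2) of Assumptions \ref{assumptions}. It satisfies (3) because $\cH$ is pro-$p$, and (4) after conjugating the $\rho_v$. Apply Theorem \ref{padic} to $\rb'$ and $\cH^u$.
\end{proof}

\section{Representations with prescribed lattices and prescribed image}

\subsection{Verification of assumptions}

For connected $G$ let $h$ be the Coxeter number. Let $I_m$, $m\geq1$, be the Moy--Prasad filtration of the Iwahori subgroup $I$. Thus $I_m$ is generated by the groups $U_\beta(\varpi^j\cO)$ with $\mathrm{ht}(\beta)+jh\ge m$ and the groups $T_j=\ker(T(\cO)\to T(\cO/\varpi^j))$ with $jh\ge m$. We view $T(k)$ inside $T(\cO)$ by the Teichm\"uller lift, so that $I=T(k)I_1$.

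\begin{lem}\label{verify}
Parts (1) and (2) of Assumptions \ref{assumptions} hold in each of the following cases.
\begin{enumerate}
\item[(a)] $\zeta_p\notin F(\rb)$.
\item[(b)] $\cG\subset I$, and the induced map $\bar t:\Gamma_F\to T(k)$ satisfies $\kb\ne\chi_\beta^{p^j}\chi_\gamma$ for all $\beta,\gamma\in\Phi\cup\{0\}$ and $j\geq0$.
\end{enumerate}
For $G=\PGL_2$ and $\bar t=\diag(\chi,1)$ with $\chi$ odd, the condition in (b) is equivalent to $\chi\ne\kb^{\pm1}$.
\end{lem}

\begin{proof}
(a) A non-trivial element of $\Gal(K_0/F(\rb))$ is central in $\Gal(K_0/F)$. It acts trivially on each $A\in\Sigma$, and by a non-trivial scalar on each $A^*$. So $A^*\notin\Sigma$, and all the cohomology of $A^*$ vanishes.

(b) Let $\Sigma'$ be the set of simple $\mathbb F_p[\Gamma_F]$-constituents of the $k(\chi_\beta)$, $\beta\in\Phi\cup\{0\}$. Over $\overline{\mathbb F}_p$ these are sums of characters $\chi_\beta^{p^j}$, so the hypothesis gives $A^*\notin\Sigma'$ for $A\in\Sigma'$. The field $K_0'=F(\bar t,\mu_p)$ has degree prime to $p$. Hence $(K_0',\Sigma')$ satisfies the hypotheses of \S\ref{doubling}. Each $I_m/I_{m+1}$ is a sum of modules $k(\chi_\beta)$. Therefore $\Sigma\subset\Sigma'$, and $K_0$ is admissible for $(K_0',\Sigma')$. Now apply Lemma \ref{vanishing}(1).

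For the last assertion, note that $\kb$ is odd, while $1$ and $\chi^{\pm p^j}\chi^{\pm1}$ are even.
\end{proof}

\subsection{Lattices and images in higher rank}\label{lattices}

\begin{proof}[Proof of Theorem \ref{thmB}]
Cocycles representing the $c_i$ define, together with $\bar t$, a homomorphism $\rb:\Gamma_F\to I/I_2$. Let $\cH=I_2$, and let $\cG\subset I$ be the preimage of the image of $\rb$. Assumptions \ref{assumptions} hold by hypothesis and Lemma \ref{verify}(b). By Lemma \ref{iwahori} we have $\cH=\cH^u$. Apply Theorem \ref{thmA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
(1) By the Grunwald--Wang theorem, a homomorphism $\rho_0:\Gamma_F\to\Delta$ can be prescribed at the real places and at finitely many places not dividing $2$. We send every complex conjugation to the odd involution, and we make $\rho_0$ trivial above $p$. We also send the Frobenius elements at some places split in $F(\mu_p)$ to generators of $\Delta$. Then $\rho_0(\Gamma_{F(\mu_p)})=\Delta$, and so $\zeta_p\notin F(\rho_0)$.

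Let $\rb$ be the image of $\rho_0$ in $\Delta\cH/\cH$. For $v\nmid p$ the lift $\rho_0|_{\Gamma_v}$ has finite image, so it is generic. For $v\mid p$ take $\lambda\circ\kappa^e$, where $\lambda$ is a regular cocharacter of $T$, and $e=(p-1)p^a$ is so large that the image lies in $\cH$. This lift is crystalline and regular. It is generic because $\fg(1)$ is a sum of odd powers of $\kappa$. Apply Lemma \ref{verify}(a) and Theorem \ref{thmA}.

(2) These are the types whose Weyl group contains $-1$, equivalently whose exponents are all odd. Let $\delta^\vee$ be half the sum of the positive coroots. Decomposing $\fg$ under a principal $\mathfrak{sl}_2$ shows that $\delta^\vee(-1)$ has trace $-\mathrm{rank}(G)$, so it is odd. By Lemma \ref{iwahori} we may take $\cH=I_1$ and $\Delta=T(k)$ in (1).

(3) Let $G\subset\GSp_{2n}$ be the subgroup with multiplier in $\mu_{|k|-1}$. Index the standard basis by $\pm1,\dots,\pm n$, with $i$ paired to $-i$. Let $d(i,j)$ be the length of a shortest directed path from $i$ to $j$. Then $d(i,j)=d(-j,-i)$. For $i\ne j$ let $U_{ij}$ be the root group with entries in the positions $(i,j)$ and $(-j,-i)$. Let $\cH$ be generated by the groups $U_{ij}(\varpi^{d(i,j)}\cO)$, and let $\Delta$ be the Teichm\"uller lift of the diagonal torus of $\GSp_{2n}(k)$. Then $\cH$ is open and pro-$p$, and $\Delta$ contains the odd involution $\diag(1_n,-1_n)$. By (1) there is a regular geometric $\rho$ with image $\Delta\cH$.

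The diagonal characters $\chi_i$ of $\Delta$ are distinct. So the $\cO$-algebra generated by the image contains the matrix units $e_{ii}$, and it equals
\[
R=\bigoplus_{i,j}\varpi^{d(i,j)}\cO e_{ij}.
\]
Let $\mathfrak r$ be its radical, and let $i\ne j$. There is a non-split $R$-module extension of $\chi_j$ by $\chi_i$ if and only if $e_{ii}(\mathfrak r/\mathfrak r^2)e_{jj}\ne0$. This means that $d(i,j)<d(i,l)+d(l,j)$ for all $l\ne i,j$, that is, $(i,j)$ is an edge. Such an extension is killed by $\varpi$, and it is a quotient of the projective module $Re_{jj}$, which is a stable lattice in $\rho$. So the extension graph, with edges drawn from submodule to quotient, is the given graph.
\end{proof}

\subsection{Modular forms}\label{modular}

\begin{proof}[Proof of Theorem \ref{thmD}]
(1) By Tate's theorem $\rho$ has a finitely ramified lift to $\GL_2(\overline\Q_p)$. Its restriction to $\Gamma_p$ has a de Rham lift; for both facts see \cite[\S\S2.1, 3.2]{Pat19}. The two lifts differ by a character of $\Gamma_p$. On inertia this character agrees with a character of $\Gamma_\Q$ unramified outside $p$. After twisting we therefore have a finitely ramified, odd, irreducible lift which is de Rham with distinct Hodge--Tate weights. For $p\ge5$ every such representation is a twist of the representation of a newform \cite[Theorem 1.0.4]{Pan22}.

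(2) For a matrix $g\in\Gamma_0(p^n)$ with diagonal entries $a,d$ put $\theta(g)=a/d$. This defines a surjective homomorphism to $(\cO/p^n)^\times$.

Suppose that $n\ge3$. Let $g$ be quasi-unipotent, with eigenvalue ratio $\zeta$. Since $[E(\zeta):E]\le2$ and $p\ge5$, the root of unity $\zeta$ has order prime to $p$. Computing $\mathrm{tr}(g)^2/\det(g)$ in two ways gives
\[
(\theta(g)-\zeta)(\theta(g)-\zeta^{-1})\equiv0\pmod{p^3}
\]
in the unramified ring $\cO[\zeta]$. So $\theta(g)\equiv\zeta^{\pm1}\pmod{p^2}$. Thus the projection of $\theta$ to the $p$-part of $(\cO/p^2)^\times$ kills all quasi-unipotent elements. A surjection $\Gamma_\Q\to\Gamma_0(p^n)$ therefore gives a $(\Z/p)^{[E:\Q_p]}$-extension of $\Q$ unramified outside $p$. By the Kronecker--Weber theorem $E=\Q_p$.

Conversely, put $j=\lceil n/2\rceil$ and $\cH=\ker(\theta\bmod p^j)$. For $x\in p^j\cO$ the unipotent element
\[
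\begin{pmatrix}1+x&1\\-x^2&1-x\end{pmatrix}
\]
lies in $\cH$. In its Iwahori decomposition the diagonal factor is $\diag(1+x,(1+x)^{-1})$, and the other two factors are unipotent elements of $\cH$. These diagonal factors fill out $T_j$, so $\cH=\cH^u$. If $n\le2$, then $\Gamma_0(p^n)=T(k)\cH$, and Theorem \ref{thmC}(1) applies.

If $E=\Q_p$, take $\rho_0=\diag(\varepsilon\kappa^e,1)$. Here $e>1$ is prime to $p(p-1)$, and $\varepsilon$ is a non-trivial even quadratic character unramified at $p$. Then $\rho_0$ is odd, is generic at every place, and maps onto $\Gamma_0(p^n)/\cH=(\Z/p^j)^\times$. Since $\varepsilon\kb^e\ne\kb^{\pm1}$, Lemma \ref{verify} and Theorem \ref{thmA} apply to $\rho_0\bmod\cH$. In both cases we conclude by (1).
\end{proof}

For completeness we spell out the criterion that results for the question of Gee and Pozzi. Two lattices in rank two are visible on the lattice midway between them. This case is therefore a lifting problem modulo a power of $\varpi$, of the kind studied in \cite{NP26}, and it does not need the full generality of Theorem \ref{thmA}.

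\begin{cor}
Let $p\ge5$, let $\chi\ne\kb^{\pm1}$ be an odd character $\Gamma_\Q\to\overline{\mathbb F}_p^\times$, and let $\rb_1$, $\rb_2$ be non-split extensions of $1$ by $\chi$ and of $\chi$ by $1$. They are reductions of two lattices of one newform of weight at least $2$ if and only if the following holds. There are $E$, an integer $e\ge1$, a character $\psi:\Gamma_\Q\to(\cO/\varpi^{e+1})^\times$ lifting $\chi$, and cocycles $c_1\in Z^1(\Gamma_\Q,k(\chi))$, $c_2\in Z^1(\Gamma_\Q,k(\chi^{-1}))$ defining representations isomorphic to $\rb_1$, $\rb_2$, such that
\[
\begin{pmatrix}\psi&\varpi^ec_1\\\varpi^e\chi c_2&1\end{pmatrix}\bmod\varpi^{e+1}
\]
has a generic lift to $\PGL_2(\cO)$ at $p$ and at every prime where it ramifies.
\end{cor}

\begin{proof}
Given the newform, enlarge $E$ so that the two lattices are at even distance $2e$ in the tree. On the middle lattice the off-diagonal entries are divisible by $\varpi^e$, so the diagonal entries are characters modulo $\varpi^{e+1}$. The projective representation thus has the displayed form. It is generic everywhere by purity.

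Conversely, let $\cH$ be the principal congruence subgroup of level $\varpi^{e+1}$. It is generated by unipotent elements, since $\mathfrak{sl}_2(\cO)$ has a basis of nilpotent matrices. Lemma \ref{verify} and Theorems \ref{thmA} and \ref{thmD}(1) give a newform whose projective representation lifts the displayed one. Twist by a character of finite order so that the diagonal entries reduce to $\chi$ and $1$. Conjugating by $\diag(\varpi^{\pm e},1)$ gives the two lattices.
\end{proof}

\appendix

\section{Lemmas}

\begin{lem}\label{power}
Let $N$ be a normal subgroup of a finite group $\Pi$, and let $\Omega$ be a finite non-empty set. Define $\widetilde\Pi$ and $\widetilde N$ as in the proof of Theorem \ref{finite}, with $\Pi$ embedded diagonally.
\begin{enumerate}
\item If elements $t_j$ normally generate $N$ in $\Pi$, then they normally generate $\widetilde N$ in $\widetilde\Pi$.
\item For $i\ge1$ we have $\gamma_iN\subset\gamma_i\widetilde N\subset\gamma_iN\cdot(\gamma_{i+1}N)^\Omega$.
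\end{enumerate}
\end{lem}

\begin{proof}
We have $\widetilde N=N\cdot(N')^\Omega$. The normal closure of the $t_j$ contains the diagonal $N$. Taking commutators with elements of $N^\Omega$ supported in one coordinate, we see that it contains $N'$ in each coordinate. This proves (1). For (2), an $i$-fold commutator in $N$ depends, modulo $\gamma_{i+1}N$, only on its entries modulo $N'$.
\end{proof}

\begin{lem}\label{analytic}
Let $\cT\subset\fg^d$ be a subspace. Let $y$ be an analytic map from a neighborhood of $0$ in $E\times\cT$ to $\cG^d$. Trivializing tangent spaces by right translation, assume that the derivative of $y(0,\cdot)$ at $0$ is the inclusion of $\cT$, and that $\cT$ contains the tangent space to the conjugacy class of $y(0,0)$. Put $Z=\cT\cap L^d$. Then the following holds for all large enough $c$.

Let $u\in\varpi^c\cO$, and let $g_1,\dots,g_d$ generate a quotient of $\Gamma_v$. Suppose that, for every $x\in\varpi^cZ$, sending $(g_i)$ to $y(u,x)$ defines a homomorphism. Then these homomorphisms form a local condition of level $c$ and rank $\dim\cT$. Evaluation at $(g_i)$ identifies $Z_v$ with $Z/\varpi^MZ$.
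\end{lem}

\begin{proof}
The function $\log\big(y(u,x+x')y(u,x)^{-1}\big)-x'$ is analytic near $0$. It vanishes for $x'=0$ and has no linear terms. So for large $c$ we have $y(u,x)\equiv y(0,0)\pmod{\cU_M}$ and
\[
y(u,x+\varpi^bz)\equiv\exp(\varpi^bz)\,y(u,x)\pmod{\cU_{b+M}}
\]
whenever $u\in\varpi^c\cO$, $x\in\varpi^cZ$, $z\in Z$, and $b\ge c$.

Two homomorphisms which agree modulo $\cU_b$ differ modulo $\cU_{b+M}$ by a cocycle with values in $W$. This cocycle is determined by its values at the $g_i$. Since $Z$ is saturated in $L^d$, the congruence therefore identifies $Z/\varpi^MZ$ with a free module of cocycles having the required property. For $\xi\in L$ the tuple $(1-y(0,0))\xi$ lies in $\cT\cap L^d$, so this module contains the coboundaries.
\end{proof}

\begin{lem}\label{lazard}
There is an integer $b_2\geq0$, depending only on $\rb$, $\cG$, and $L$, such that $\varpi^{b_2}$ kills $H^1(\Pi,L/\varpi^ML)$ for all $M$ and for all finite quotients $\Pi$ of $\widehat\cG=\cG\times_{\cG/\cH}\Gal(K_0(\mu_{p^\infty})/F)$ through which the action factors.
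\end{lem}

\begin{proof}
The compact $p$-adic Lie group $\widehat\cG$ has Lie algebra $\fg\oplus\Q_p$. By Lazard \cite{Laz65} the modules $H^i(\widehat\cG,L)$ are finitely generated, and $H^1(\widehat\cG,\fg)$ embeds in Lie algebra cohomology. The latter vanishes by Whitehead's lemma, since $\fg$ has no invariants. The group $H^1(\widehat\cG,L/\varpi^ML)$ is an extension of $H^2(\widehat\cG,L)[\varpi^M]$ by a quotient of the finite group $H^1(\widehat\cG,L)$. So its exponent is bounded independently of $M$. Finally, inflation is injective on $H^1$.
\end{proof}

\begin{lem}\label{iwahori}
Let $G$ be connected and adjoint, with $-1$ in its Weyl group. Then $I_1$ is generated by unipotent elements. So is $I_2$ if $G$ has rank at least $3$ or type $G_2$.
\end{lem}

\begin{proof}
It suffices to generate $T_1$. With $d=1+xy$ we have
\[
\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\y&1\end{pmatrix}
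=\begin{pmatrix}1&0\\y/d&1\end{pmatrix}\begin{pmatrix}d&0\\0&d^{-1}\end{pmatrix}\begin{pmatrix}1&x/d\\0&1\end{pmatrix}.
\]
Hence $U_\beta(\cO)$ and $U_{-\beta}(\varpi\cO)$ generate a group containing $\beta^\vee(1+\varpi\cO)$. Both lie in $I_m$ when $m\le\mathrm{ht}(\beta)\le h-m$. We must show that the coroots of these $\beta$ span $X_*(T)\otimes\Z_p$.

For $m=1$ all positive roots occur. In our types the coroot lattice has $2$-power index in $X_*(T)$, so we are done.

Let $m=2$ and let the rank be at least $3$, so that $h\ge6$. Every simple root lies in a chain $\beta_1,\beta_2,\beta_3$ of three consecutive nodes of the Dynkin diagram. The roots $\beta_1+\beta_2$, $\beta_2+\beta_3$, and $\beta_1+\beta_2+\beta_3$ have allowed heights, and they span the same lattice as the $\beta_i$. Coroots are identified with roots up to powers of $2$, and the claim follows.

In type $G_2$ let $a$ and $b$ be the short and long simple roots. The roots $a+b$, $2a+b$, and $3a+b$ have allowed heights. Their coroots are $a^\vee+3b^\vee$, $2a^\vee+3b^\vee$, and $a^\vee+b^\vee$, and these span $X_*(T)$.
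\end{proof}

\end{document}
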